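\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}
\newcommand{\gap}{\operatorname{gap}}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\cP}{\mathcal P}
\newcommand{\cC}{\mathcal C}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}

\begin{document}
\title[Flag blenders and strong unstable foliations]{Creation of flag blenders and minimality of strong unstable foliations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a $C^1$-generic diffeomorphism with a strong unstable foliation either has a trapping region or has all its strong unstable leaves dense. The center may have any dimension, and no volume is assumed to be preserved.
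\end{abstract}

%----------------------------------------------------------
\section{Introduction}
%----------------------------------------------------------

A basic question about a partially hyperbolic system is where its strong unstable leaves go. A leaf cannot leave a trapping region, and one expects this to be the only obstruction to its density for a typical system.

This is well understood when the center is one-dimensional. C. Bonatti, L. D\'{\i}az and R. Ures \cite{BDU} proved that one of the two strong foliations is minimal for an open and dense set of robustly transitive partially hyperbolic diffeomorphisms in dimension three. E. Pujals and M. Sambarino \cite{PS} gave a criterion for robust minimality. S. Crovisier, R. Potrie and M. Sambarino \cite{CPS} proved that, open and densely, there are finitely many minimal unstable laminations. A. \'Avila, S. Crovisier and A. Wilkinson \cite{ACW} treated Anosov diffeomorphisms of $\mathbb T^3$ with expanding center. Recently Crovisier and Potrie \cite{CP} obtained the dichotomy between trapping regions and minimality. All these works use that the center is a line.

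For larger centers, the closest result is conservative. J. Rodriguez Hertz \cite{RH} has announced that a generic volume preserving diffeomorphism has no proper invariant strong unstable lamination. Her argument uses the invariant volume through Pesin's formula.

The aim of this paper is to settle the problem in any center dimension, without an invariant volume. A related construction is the creation of blenders by F. Rodriguez Hertz, M. A. Rodriguez Hertz, A. Tahzibi and R. Ures \cite{RRTU}, which follows C. Bonatti and L. D\'{\i}az \cite{BD96,BD08}. There the map is first made affine near selected orbits, so that perturbing it becomes linear algebra. The resulting blender then lends an invariant manifold the one dimension it lacks. Blenders of this kind enter the proof of Theorem \ref{robust}. For Theorem \ref{main} we build a blender that is met by every strong unstable leaf and that separates all the center directions. The missing dimensions are then supplied one at a time.

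Let $M$ be a closed connected manifold of dimension $d$, and fix $1\le u<d$. Let $\cP$ be the open set of $C^1$ diffeomorphisms with a dominated splitting $TM=E\oplus E^u$, where $E^u$ is uniformly expanded and has dimension $u$. Nothing is assumed about $E$. Let $\cW^u$ be the foliation tangent to $E^u$. Our main result is the following.

\begin{theorem}\label{main}
For $f$ in a residual subset of $\cP$, the foliation $\cW^u$ has finitely many minimal sets. Each of them contains a hyperbolic periodic point, and they are exactly the connected components of the quasi-attractors of $f$. In particular, either $f$ has a trapping region or every leaf of $\cW^u$ is dense in $M$.
\end{theorem}

For instance, all the strong stable and strong unstable foliations of a generic transitive Anosov diffeomorphism are minimal, in any dimension. The conclusion of Theorem \ref{main} is generic, and we do not claim that it is open in general. It is open in the following situation.

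\begin{theorem}\label{robust}
Let $\mathcal O$ be an open set of partially hyperbolic diffeomorphisms, with splitting $E^s\oplus E^c\oplus E^u$ and center of any dimension. Assume that each of them has a hyperbolic periodic point of index $\dim E^u$ and has no trapping region. Then $\cW^u$ is minimal for every diffeomorphism in an open and dense subset of $\mathcal O$.
\end{theorem}

%----------------------------------------------------------
\section{Sketch of the proof}
%----------------------------------------------------------

The terms used here are defined in Section \ref{prelim}. We work inside an arbitrary small open set $\cU_0\subset\cP$. First we paste many tiny affine cells into the map, as in Franks' lemma and the Pasting Lemma \cite{AM}. An unstable arc can choose which cells it visits, and so it can choose how its derivative is perturbed.

\begin{theorem}\label{t.blender}
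There is a nonempty open set $\cU_1\subset\cU_0$ of diffeomorphisms having a flag blender, all with the same data. For $g\in\cU_1$, every strong unstable leaf contains an arc, and every open set has an iterate containing an arc.
\end{theorem}

Invariant families of discs are used to define blenders in \cite{BBD}. Mixing directions by small linear perturbations along long orbit segments is a technique of Ma\~n\'e and of Bochi and Viana \cite{BV}.

Next we go up the flag. Each direction either leads to the stable manifold of a periodic point or can be made expanding along some orbit. This is a version of the property SH of \cite{PS} for a whole flag.

\begin{theorem}\label{t.up}
There are a nonempty open set $\cV\subset\cU_1$ and a finite set $P$ of hyperbolic periodic orbits such that $(H_k)$ holds on $\cV$ for $2\le k\le d$. Moreover, every $d$-strip is captured within a number of generations that depends only on its width.
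\end{theorem}

Finally we go down the flag. A small random translation makes a $k$-dimensional strip sweep out a $(k+1)$-dimensional one. A strip has so many independent chances that a single perturbation works for all strips.

\begin{theorem}\label{t.down}
For every $\theta>0$ there is an open and dense set of $g\in\cV$ for which every strong unstable leaf meets the $\theta$-neighborhood of $P_g$.
\end{theorem}

Random perturbations in small balls are used for another purpose in \cite{GE}. Perturbations of fixed $C^1$ size and vanishing $C^0$ size are used in \cite{RH}. The three theorems are proved in Sections \ref{s.blender}, \ref{s.up} and \ref{s.down}, and Section \ref{s.end} deduces the main results.

%----------------------------------------------------------
\section{Preliminaries}\label{prelim}
%----------------------------------------------------------

\subsection{Definitions}

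A \emph{trapping region} is an open set $U\ne\emptyset,M$ with $f(\overline U)\subset U$. A \emph{quasi-attractor} is a chain transitive compact invariant set that is $M$ or an intersection of trapping regions. A \emph{minimal set} of $\cW^u$ is a minimal nonempty compact union of leaves. The \emph{index} of a hyperbolic periodic point is its unstable dimension.

We fix a metric, a cone field $\cC$ around $E^u$ and constants $1<\lambda<B$. We assume that each $g\in\cU_0$ maps $\cC$ strictly into itself, expands its vectors by $\lambda$, and satisfies $\|Dg^{\pm1}\|\le B$. Small objects are read in exponential charts, and nearby tangent spaces are identified. The letters $c,C$ denote positive constants that may change from line to line. We write $a\asymp b$ if $a/b$ lies between two such constants.

The singular values of a linear isomorphism $A$ are $a_1(A)\ge\dots\ge a_d(A)$. For a subspace $F$ we put
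$$\gap(A,F)=\mathfrak m(A|F)\,/\,\|A/F\|,$$
where $\mathfrak m$ is the conorm and $A/F$ is the map induced on the quotient by $F$. The gap is supermultiplicative and is at most $a_i/a_{i+1}$, where $i=\dim F$. The action of $A$ on the Grassmannian has derivative of norm at most $1/\gap(A,F)$ at $F$. The \emph{$\delta$-cone} of $F$ is the set of graphs of linear maps $F\to F^\perp$ of norm at most $\delta$.

\begin{definition}[Arcs and strips]
Fix small $\ell,\delta>0$. An \emph{arc} is a $C^1$ curve $\gamma$ of length in $[\ell,2\ell]$ together with a flag $F_1\subset\dots\subset F_d$. We require that $\gamma$ be tangent to the $\delta$-cone of $F_1$ and that this cone lie in $\cC$. A \emph{$k$-strip} over $\gamma$ is a $C^1$ $k$-disc that contains $\gamma$ in its interior and is tangent to the $\delta$-cone of $F_k$. Its \emph{width} is the distance within it from $\gamma$ to its boundary.
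\end{definition}

\begin{definition}[Flag blender]
The data are $\ell,\delta,\rho_0>0$, integers $0<t_*<m$, and a finite union $R$ of disjoint open balls. We say that $g$ has a \emph{flag blender} if every arc $\gamma$ has three \emph{children}, two \emph{plain} and one \emph{marked}. They are arcs $\gamma'\subset g^m(\gamma)$ of length $3\ell/2$, whose preimages are $\ell/10$ apart. If $g^m(y)$ is $\rho_0$-close to a child $\gamma'$ with flag $(F_i')$, then:
\begin{enumerate}
\item[(B1)] For $i<d$, the map $Dg^m(y)$ has gap at least $4$ at every plane of the $\delta$-cone of $F_i$, and it sends this cone into the $\delta/100$-cone of $F_i'$.
\item[(B2)] If $\gamma'$ is plain, then $g^t(y)\notin R$ for $0\le t<m$. If $\gamma'$ is marked, the only exception is $g^{t_*}(y)$, which lies in a fixed compact subset of $R$.
\end{enumerate}
We also require that each $g^{-t}(\gamma')$, $0\le t\le m$, be tangent to the $1/10$-cone of a line.
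\end{definition}

A \emph{branch} of $n$ \emph{generations} is a sequence of arcs $\gamma_0,\dots,\gamma_n$, each a child of the previous one. It is \emph{plain} if all these children are plain. Its \emph{interval} is $g^{-mn}(\gamma_n)$. A point $x$ \emph{follows} the branch if $g^{mi}(x)$ is $\rho_0$-close to $\gamma_i$ for all $i$. For such a point we write
$$a_i(s,t)=a_i\big(Dg^{t-s}(g^sx)\big),\qquad 0\le s\le t\le mn.$$
By (B1), the image of a $k$-strip contains a $k$-strip over each child. If $k\ge2$, the latter contains a $(k-1)$-strip of comparable width.

To a finite set $P$ of hyperbolic periodic orbits we attach a compact forward invariant set $S_g\subset W^s(P_g)$. It is the union of the forward orbits of finitely many discs that depend continuously on $g$. We take the open set $\cV$ small, so that $g^n(S_g)$ converges to $P_g$ uniformly in $g\in\cV$.

\begin{definition}[Capture]
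A strip $\Sigma$ is \emph{captured} by $g$ within $n$ generations, with margin $\kappa$, if $\tilde g^{mn}(\psi(\Sigma))$ meets $S_{\tilde g}$ for every $\tilde g\in\cV$ that is $\kappa$-close to $g$ in the $C^1$ topology and every continuous $\psi:\Sigma\to M$ that is $\kappa$-close to the inclusion.
\end{definition}

Margins will depend only on $n$ and on the width, and we usually omit them. If a strip contained in $g^{mj}(\Sigma)$ is captured within $n$ generations, then $\Sigma$ is captured within $n+j$.

\begin{definition}[Property $(H_k)$]
There are $c,C>0$ and, for each $\rho>0$, a time $t_\rho$ with the following property. Let $g\in\cV$ and $n\ge1$, and let $\Sigma$ be a $(k-1)$-strip of width at least $\rho$. Then either $\Sigma$ is captured within $n$ generations, or its arc has a plain branch of $n$ generations on whose interval
\begin{equation}\label{e.exp}
a_k(s,t)\ge C^{-1}e^{c(t-s)}
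\end{equation}
for all $t_\rho\le s\le t\le mn$.
\end{definition}

\subsection{Preliminary results}

The next statement collects consequences of the connecting lemma for pseudo-orbits. Item (1) is proved in \cite[\S2.4]{CP}, following \cite[\S5]{BC}. That proof uses only the connecting lemma and the semicontinuity of the closure of a leaf, and not the dimension of the center.

\begin{theorem}[\cite{BC,ABCDW}]\label{t.generic}
The following holds for generic $f\in\cP$.
\begin{enumerate}
\item Let $\Lambda$ be minimal among the nonempty compact invariant unions of leaves of $\cW^u$. If $\Lambda$ contains a periodic point, it is a quasi-attractor.
\item Suppose $f$ has no trapping region. Then the indices of its periodic orbits form an interval, and orbits of equal index are homoclinically related. Any two orbits of different indices form a heterodimensional cycle after an arbitrarily small perturbation.
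\end{enumerate}
\end{theorem}

We also need the dissipative form of the theorem of \cite{RRTU}. See \cite[\S4]{BD08} and \cite[\S4]{BBD}.

\begin{theorem}[Bonatti, D\'{\i}az]\label{t.BD}
Let $f$ have a heterodimensional cycle between saddles of indices $i$ and $i-1$. Arbitrarily close to $f$ there is an open set of diffeomorphisms with saddles $p',q'$ of indices $i$ and $i-1$ such that $W^s(p')$ contains a disc with this property: every $C^1$-close disc meets the unstable set of a transitive hyperbolic set (a blender) containing $q'$.
\end{theorem}

By the $\lambda$-lemma, the closure of $W^u(O(q'))$ then contains $W^u(O(p'))$, where $O(\cdot)$ denotes the orbit.

\begin{proposition}[\cite{G}, {\cite[Proposition 1.4 and its proof]{C}}]\label{p.closing}
Let $\nu$ be an ergodic hyperbolic measure whose splitting into stable and unstable spaces extends to a dominated splitting over its support. Then there are $z\in\operatorname{supp}\nu$ and hyperbolic periodic points $p_j\to z$, with the index of $\nu$, whose stable manifolds contain discs centered at $p_j$ of a fixed radius. These discs can be taken as nearly tangent as we wish to the stable bundle at $z$.
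\end{proposition}

We use two more standard facts. First, if $a_i/a_{i+1}$ grows uniformly exponentially along all orbit segments of a compact invariant set, then this set has a dominated splitting at the place $i$ \cite{BG}. Second, we use the local lemma \cite{EL}. If each of finitely many events has probability at most $p$ and is independent of all but $D$ of the others, and $ep(D+1)\le1$, then with positive probability none occurs.

%----------------------------------------------------------
\section{Creation of flag blenders}\label{s.blender}
%----------------------------------------------------------

\subsection{The linear model}

The point of the next lemma is that $\eta$ does not depend on the $A_j$, so finitely many perturbations serve for all of them.

\begin{lemma}\label{l.linear}
For $0<\eps<1$ there are $J\ge1$ and $\eta>0$ with the following property. Given $A_1,\dots,A_J\in GL(d,\mathbb R)$ and a flag $(F_i)$, there are $L_j$ with $\|L_j-I\|\le\eps$ such that
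$$\gap(A_JL_J'\cdots A_1L_1',F_i)\ge4\qquad\text{for all }i<d,$$
whenever $\|L_j'-L_j\|\le\eta$ for all $j$.
\end{lemma}

\begin{proof}
Let $\omega_l$ be the unit $l$-vector of $F_l$. We begin with two observations.

(a) There is $c_1=c_1(\eps,d)>0$ such that, for every $A$, some $L$ with $\|L-I\|\le\eps/10$ satisfies $|\Lambda^l(AL)\omega_l|\ge c_1\|\Lambda^lA\|$ for all $l$. Indeed, $\prod_l|\Lambda^l(AL)\omega_l|^2/\|\Lambda^lA\|^2$ is a polynomial in $L$ of bounded degree, and it equals $1$ at a suitable orthogonal matrix. So its supremum on the $\eps/10$-ball is bounded below, while each factor is bounded above there.

(b) If $|\Lambda^lA\,\omega_l|\ge c\|\Lambda^lA\|$ for all $l$, then $\gap(A,F_i)\ge c^2a_i/a_{i+1}$. This follows from
$$\mathfrak m(A|F_i)\ge\frac{|\Lambda^iA\,\omega_i|}{\|\Lambda^{i-1}A\|},\qquad \|A/F_i\|\le\frac{\|\Lambda^{i+1}A\|}{|\Lambda^iA\,\omega_i|}.$$

Call a perturbed product of the $A_j$ \emph{tight} if, for each $l$, the norm of its $l$-th exterior power is at least $c\prod_j\|\Lambda^lA_j\|$. Here $c$ may depend only on $\eps$, $d$ and the number of factors.

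Fix $i$ and a block of $J_0$ factors. Applying (a) before each factor gives a tight product $A^0$. Let $H$ be spanned by its $d-i$ least expanded singular directions. Before each factor insert $I+\tau\Pi$, where $\Pi$ is the orthogonal projection whose kernel is the current image of $H$. The new product $A^\tau$ equals $A^0$ on $H$, and it equals $(1+\tau)^{J_0}A^0$ on the quotient by $H$. Hence
$$a_i(A^\tau)/a_{i+1}(A^\tau)\ge(1+\tau)^{J_0}.$$
The product over $l$ of the squared Hilbert--Schmidt norms of $\Lambda^lA^\tau$ is a polynomial in $\tau$ of degree bounded in terms of $J_0$ and $d$. As in (a), it follows that $A^\tau$ is tight for some $\tau\in[\eps/20,\eps/10]$.

Now concatenate $d-1$ such blocks, one for each $i$, and apply (a) before each block to the current image of the flag. The total product $A$ is tight. By (b),
$$|\Lambda^lA\,\omega_l|\ge c_2\|\Lambda^lA\|,\qquad\gap(A,F_i)\ge c_2(1+\eps/20)^{J_0}$$
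for all $l$ and $i$, with $c_2$ independent of $J_0$. By tightness there is $\eta=\eta(\eps,d,J_0)$ such that changing the perturbations by $\eta$ changes each $\Lambda^lA$ by at most $|\Lambda^lA\,\omega_l|/2$. By (b) again, all the gaps of the changed product are at least $c_3(1+\eps/20)^{J_0}$, with $c_3$ independent of $J_0$. We choose $J_0$ large.
\end{proof}

\subsection{The affine cells}

Fix $f\in\cU_0$ and a small $\eps$, and take $J,\eta$ from Lemma \ref{l.linear}. The \emph{labels} are the matrices of a finite $\eta$-net of the $\eps$-ball around $I$, including $I$, and one more label $*$ whose matrix is $I$. Let $q$ be their number.

Let $Q$ be a large integer and let $r>0$ be small depending on $Q$. Put $\ell=Qr$ and $\sigma=Q^2r$. The \emph{sites} are the points of a maximal $r$-separated subset of $M$. Some sites will receive a label. A labelled site is \emph{active} if no other labelled site lies within distance $\sigma$. In an exponential chart at an active site with matrix $L$, put
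$$h(v)=v+\chi(|v|/r)(L-I)v,$$
where $\chi=1$ on $[0,5]$ and $\chi=0$ on $[10,\infty)$. Elsewhere $h$ is the identity. Then $g_1=f\circ h$ is $C\eps$-close to $f$, with $C$ independent of $Q$ and $r$. So $g_1\in\cU_0$.

As $r\to0$, any bounded number of iterates of $f$ become affine on sets of diameter $O(r)$, up to errors that are $o(1)$ in the derivative. We use this without further comment.

\begin{lemma}\label{l.dodge}
There are $T,C_1$, independent of $Q$ and $r$, with the following property. Let $D$ be a ball of radius $\rho\in[C_1b,\sigma/C_1]$ in a strong unstable leaf of $g\in\cU_0$. Then $D$ contains a ball whose first $T$ iterates, starting with itself, stay at distance $b$ from the active sites, and whose $T$-th iterate contains a ball of radius $2\rho$. The same holds for $f$ and a nearly straight curve tangent to $\cC$.
\end{lemma}

\begin{proof}
Take $T$ with $\lambda^T\ge20T$. Each of the first $T$ iterates of $D$ meets the $b$-neighborhood of at most one active site. The corresponding subset of $D$ has diameter at most $Cb$. Place $T+1$ balls of radius $\rho/10T$ in $D$, at mutual distance at least $\rho/10T>Cb$. One of them avoids these $T$ subsets.
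\end{proof}

Fix $n'$ with $\lambda^{n'}\ge100C_1$. Put $C_2=100B^{n'}$ and $n=\lceil(3d+3)\log Q/\log\lambda\rceil$.

\begin{lemma}\label{l.hit}
For $Q$ large and $r$ small, the labels can be assigned so that the following holds. Let $o$ be a label. Every curve of length $\ell/10$ that is tangent to $\cC$ and sufficiently straight (depending only on $Q$) contains a point $y$ such that:
\begin{enumerate}
\item $f^n(y)$ is within $2r$ of an active site with label $o$;
\item for all other $t\in[0,n+n']$, the point $f^t(y)$ is at distance at least $C_2r$ from the active sites.
\end{enumerate}
\end{lemma}

\begin{proof}
Label each site independently with probability $p=Q^{-3d}$, choosing the label uniformly. It is enough to obtain the conclusion, with $r$ in (1) and $2C_2r$ in (2), for a net of geodesic segments of precision $B^{-n-n'}r/10$. Fix one such segment and a label $o$. Let $I$ be the $n$-th iterate of the segment, so $|I|\ge\lambda^n\ell/10$.

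For $-n\le j\le n'$, $j\ne0$, the displacement $f^j(y)-y$ is either large on $I$ or nearly affine on $I$. In the second case its derivative has norm at least about $1-1/\lambda$. Hence some $y\in I$ is displaced by at least $c|I|/n$ by all these iterates. Around this point we get a piece $I'\subset I$, with $|I'|\ge c|I|/n$, that is at distance at least $10\sigma$ from all these $f^j(I')$.

Condition on the labels outside the $3\sigma$-neighborhood of $I'$. This determines the active sites near the other $f^j(I')$. They are $\sigma$-separated, and $|f^j(I')|\ge c\ell/n$. So each $j$ excludes a proportion at most $Cn/Q$ of $I'$ by (2). Since $n=O(\log Q)$, half of $I'$ satisfies (2).

Choose $c|I'|/\sigma$ points in this half, mutually $4\sigma$-separated. For each of them, the nearest site is active with label $o$ with probability at least $p/2q$. These events are independent. So the failure probability is at most $\exp(-cQ^2/nq)\le e^{-Q}$.

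Since $B^n$ is polynomial in $Q$, each failure event shares sites with only polynomially many others, uniformly in $r$. The local lemma applies.
\end{proof}

\subsection{Proof of Theorem \ref{t.blender}}

Start with a sufficiently straight curve of length $\ell/10$ tangent to $\cC$, and a label. Take $y$ from Lemma \ref{l.hit}, and the piece around $y$ whose $n$-th iterate has length $r$. Under $g_1$ this piece meets the support of $h$ only at time $n$ during the first $n+n'$ steps. At that time it lies where $h$ is linear with the chosen matrix. At time $n+n'$ its length is at least $100C_1r$. We then apply Lemma \ref{l.dodge} repeatedly with $b=30r$, and obtain a curve of length $3\ell/2$. We call this a \emph{move}. Its duration $m_0$ depends only on $Q$.

A generation consists of $1+J'J$ moves, where $4^{J'}B^{-4m_0}\ge1000$. Let $m$ be its duration. Given an arc $\gamma$, take three pieces of length $\ell/10$, at distance at least $\ell/10$ from each other and from the ends. In the first move use the label $I$ for two pieces and $*$ for the third. Put $t_*=n$, and let $R$ be the union of the balls of radius $5r$ around the active sites labelled $*$.

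For the remaining moves, apply Lemma \ref{l.linear} $J'$ times in succession, each time to the current image of the flag. The $A_j$ are the derivatives of $f$ from one passage time to the next (the last one up to time $m$), along the $f$-orbit of a point of $\gamma$. We use labels $\eta$-close to the resulting $L_j$. The total linear product $A$ has gap at least $1000$ at each $F_i$, since its initial uncontrolled part has gap at least $B^{-4m_0}$. Give the children the flag $(AF_i)$.

Now choose $\delta$ small in terms of $Q$ and $m$, and then $r$ small. Choose a small neighborhood $\cU_1$ of $g_1$, and then $\rho_0$. Along the selected pieces, the derivatives of any $g\in\cU_1$ are as close as we wish to the linear ones. So the pieces stay straight enough for all the moves, and (B1) and (B2) hold.

It remains to find arcs. Choose $n_0=n_0(\delta)$ such that $Df^{n_0}$ sends every $u$-plane in $\cC$ very close to $E^u_f$, compared with $\delta$. We may assume that $r$ and $\cU_1$ were chosen after $n_0$. By Lemma \ref{l.dodge} with $b=10\ell$, every strong unstable ball of $g\in\cU_1$ of radius $10C_1\ell$ contains a point $x$ whose first $n_0$ iterates stay $10\ell$ away from the active sites. The ball of radius $3\ell$ around $g^{n_0}(x)$ in its leaf is then tangent to the $\delta/10$-cone of $E^u_f(g^{n_0}x)$. So it contains an arc, whose tangent line we complete arbitrarily to a flag. Every leaf is the $n_0$-th image of a leaf, and every open set has an iterate containing such a ball. \qed

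%----------------------------------------------------------
\section{Proof of Theorem \ref{t.up}}\label{s.up}
%----------------------------------------------------------

\subsection{Discs along a branch}

\begin{lemma}\label{l.dom}
There are $c_0,C_0>0$ such that, for every $g\in\cU_1$ and every point following a branch,
\begin{equation}\label{e.gap}
a_i(s,t)/a_{i+1}(s,t)\ge C_0^{-1}e^{c_0(t-s)}\qquad(i<d).
\end{equation}
On the image of any plane in the cone of $F_i$, the map $Dg^{t-s}$ has conorm $\asymp a_i(s,t)$ and Jacobian $\asymp a_1(s,t)\cdots a_i(s,t)$. On the quotient its norm is $\asymp a_{i+1}(s,t)$. Moreover $a_i(s,t')\asymp a_i(s,t)\,a_i(t,t')$.
\end{lemma}

\begin{proof}
Write each generation in block triangular form with respect to the images of the plane. The product equals its block diagonal part times a unipotent matrix. By (B1), the off-diagonal block of the latter has norm at most $C\sum_j4^{-j}$. This gives the first assertions. The last one follows since Jacobians are multiplicative.
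\end{proof}

Part (i) of the next lemma is the usual argument with hyperbolic times \cite{ABV}.

\begin{lemma}\label{l.discs}
Let $x$ follow a branch of $n$ generations, well within the distance $\rho_0$, and put $N=mn$. Assume \eqref{e.exp} for $t=N$ and all $s$. The constants $\rho,c',C'$ below do not depend on $x$ or on the branch. In (i) they are uniform for $g$ in a neighborhood of any given map of $\cU_1$.
\begin{enumerate}
\item[(i)] Let $D$ be a $k$-disc centered at $x$, tangent to the cone of $F_k$, of radius at least $C'e^{-cN/2}$. Then $g^N(D)$ contains a disc of radius $\rho$ centered at $g^N(x)$. Its preimage at time $s$ has diameter at most $C'e^{-c(N-s)/2}$, and its points follow the branch.
\end{enumerate}
Now let $g$ be $C^2$. Let $\Sigma\ni x$ be a $k$-disc tangent to the same cone, whose points follow the branch and whose iterates satisfy an exponential diameter bound as in (i).
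\begin{enumerate}
\item[(ii)] The numbers $a_i(s,t)$ at two points of $\Sigma$ agree up to the factor $C'$. In particular $\operatorname{diam}\Sigma\le C'/a_k(0,N)$.
\item[(iii)] Let $D'$ be a $k$-disc tangent to the same cone. Suppose each point of $\Sigma$ is $\zeta$-close to a point of $D'$ lying at distance at least $C'\zeta$ from $\partial D'$. If $\zeta'=C'\zeta\,a_k(0,N)e^{-c'N}$ is smaller than $1/C'$, then $g^N(D')$ contains a graph over $g^N(\Sigma)$ at distance at most $\zeta'$, whose points follow the branch.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Cut the orbit into blocks of a large fixed length. By Lemma \ref{l.dom} and uniform continuity, the conorm along the cone over one block is at least $a_k/C$ at all points near the orbit, with $C$ independent of the length. So vectors in the cone are contracted backwards from time $N$ at rate $c/2$, as long as the base point stays near the orbit. The claim follows by pulling back radial paths.

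(ii) Take the same $i$-plane at the two points. The distance between its two images satisfies $\theta_{j+1}\le\theta_j/2+Cd_j$, where $d_j$ is the distance between the points at generation $j$. So $\sum\theta_j$ is bounded, and the Jacobians are comparable. Now apply Lemma \ref{l.dom}.

(iii) For $y\in\Sigma$, let $E_t$ be the pullback to $g^t(y)$ of the orthogonal complement of the last $F_k$. By Lemma \ref{l.dom}, $E_t$ is uniformly transverse to the cone, and $\|Dg^{t-s}|E_s\|\le Ca_{k+1}(s,t)$. Let $v_t\in E_t$ be the vector from $g^t(y)$ to the image of $D'$. Then $|v_0|\le C\zeta$ and $v_{t+1}=Dg\,v_t+O(|v_t|^2)$. By \eqref{e.exp} and \eqref{e.gap},
$$a_{k+1}(0,t)\le Ca_k(0,N)e^{-2c'N}\qquad\text{for all }t\le N.$$
So the relative errors have bounded sum, and by induction $|v_t|\le C\zeta a_{k+1}(0,t)\le\zeta'$. The vectors $v_t$ remain defined because $D'$ grows at least like $a_k(0,t)$ until it reaches a definite size.
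\end{proof}

\begin{lemma}\label{l.rounds}
Let $k=1$, or assume $(H_k)$. After shrinking $\cV$, there are $\rho_k,N_k$ with the following property. Take a strip of width $\rho_k$ and dimension $k$ or $k-1$, and either plain child of its arc. Then the strip is captured within $N_k$ generations, or there is a plain branch of $N_k$ generations, starting with that child, over whose last arc the image contains a strip of the same dimension and width $\rho_k$. We call such a branch a \emph{$k$-round}.

Inequality \eqref{e.exp} holds with uniform constants for all $s\le t$ along any succession of $k$-rounds. A strip of any width $\rho$ is captured, or produces along a plain branch a strip of width $\rho_k$, within a number of generations depending only on $\rho$.
\end{lemma}

\begin{proof}
For $k=1$, inequality \eqref{e.exp} always holds. Otherwise apply $(H_k)$ to a $(k-1)$-strip over the child. If the branch is long compared with $t_\rho$, then \eqref{e.exp} holds for $t$ equal to the final time and all $s$, with $c/2$ in place of $c$. Since $a_{k-1}\ge a_k$, Lemma \ref{l.discs}(i) gives a final width $\rho_k$ that is independent of the initial width. Take $N_k$ large. Then $a_k$ is large over each round, and Lemma \ref{l.dom} allows us to concatenate rounds.
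\end{proof}

After each round we keep only the $\rho_k$-neighborhood of the arc in the strip. Thus its points follow the branch, and its preimages shrink exponentially.

\begin{lemma}\label{l.dist}
Let $g_0\in\cU_1$ be $C^2$. There is $K$ such that the following holds for $g$ $C^1$-close to $g_0$. Let $I$ be the interval of a branch of $n$ generations. Let $I'\subset I$ be a subinterval with $|g^tI'|\ge d_{C^0}(g,g_0)$, where $t\le mn$. Then the proportions $|g^tI'|/|g^tI|$ and $|g^{mn}I'|/|g^{mn}I|$ agree up to the factor $K$.
\end{lemma}

\begin{proof}
Put $\varrho=d_{C^0}(g,g_0)$. For $mj\ge t$, let $v_j,v_j'$ be the chords of $g^{mj}I$ and $g^{mj}I'$. They lie in the cone of $F_1$ and are comparable with the lengths. Let $A_j$ be $Dg_0^m$ at a point of $g^{mj}I$. Both chords evolve by $A_j$ with relative error at most
$$e_j=C(\varrho/|v_j'|+|v_j|).$$
Lengths grow exponentially, so $\sum e_j$ is bounded. By (B1), the angle between the chords satisfies $\theta_{j+1}\le\theta_j/2+Ce_j$. Finally, $\log(|v_j'|/|v_j|)$ changes by at most $C(\theta_j+e_j)$ at each generation.
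\end{proof}

\subsection{The inductive step}

We start with $\cV=\cU_1$ and $P=\emptyset$. Assume that Lemma \ref{l.rounds} holds for some $k<d$. We prove $(H_{k+1})$ after shrinking $\cV$ and enlarging $P$. The earlier properties are preserved by these operations.

Choose a smooth $g_0\in\cV$. Let $\Gamma_0$ be the compact set of points whose full $g_0$-orbit satisfies \eqref{e.gap}. It has a dominated splitting into lines $E_1,\dots,E_d$, with $E_1$ the strongest. Let $\Gamma\subset\Gamma_0$ be the set of orbits that also satisfy \eqref{e.exp}, with the constants for $k$-rounds and $c/2$ in place of $c$.

Let $g$ be close to $g_0$. By compactness, the iterates of the interval of a branch are close to $\Gamma_0$ at times far from both ends, and their tangent lines are close to $E_1$.

\smallskip
\emph{Step 1: avoiding thin walls.} Cover $\Gamma_0$ by $A$ charts in which no coordinate has a differential vanishing on $E_1$. We shrink them slightly, keeping a cover. Given $\eta,\tau>0$, a \emph{wall} is a set in one of these charts where one coordinate is $3\eta\tau$-close to a given multiple of $\tau$.

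We claim that there is $\eta>0$ such that, for small $\tau$ and for $g$ close to $g_0$ with $d_{C^0}(g,g_0)\le\eta\tau$, the following holds. Unless a capture occurs, the children starting the $k$-rounds can be chosen so that the iterates of the interval avoid all walls, except during initial and final periods whose lengths depend only on $\tau$. The argument is a form of Schmidt's game \cite{S}.

Take $\tau_0=\tau/C$, so that an iterate of length at most $\tau_0$ meets at most $Ad$ walls. For the interval $I$ of a branch, let $t(I)$ be the last time with $|g^tI|\le\tau_0$. It is defined once the branch is long, and its distance to the final time is $\asymp\log(1/\tau)$. Group the rounds into batches of $b$ rounds, and let $I'\subset I$ be the intervals after and before a batch. Lemma \ref{l.dist} gives $|g^{t(I)}I'|\ge e^{-Cb}\tau_0$, provided $\eta\ll e^{-Cb}$. Hence $t(I')-t(I)\le Cb$, and
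$$e^{-Cb}\tau_0\le|g^tI'|\le\tau_0\qquad\text{for }t(I)<t\le t(I').$$
So at most $CAdb$ walls are met at these times. We deal with them during the next batch.

At each round of that batch, Lemma \ref{l.dist} shows that the two plain children are at least $e^{-Cb}\tau_0$ apart at these times. The coordinates are monotone along the curves, with derivative bounded below. So each wall meets at most one of the two children, if $\eta\ll e^{-Cb}$. Choose the child that meets at most half of the remaining walls. If $2^b>CAdb$, none remains at the end of the batch. We fix such a $b$, and then $\eta$. This proves the claim.

\smallskip
\emph{Step 2: the new periodic orbits.} Fix $\beta>0$, very small compared with $\eta$, with $c/A$, and with $\eta$ times the size of the neighborhood of $g_0$ used so far. Put $\varphi=\log\|Dg_0|E_{k+1}\|$ and $E'=E_{k+1}\oplus\dots\oplus E_d$.

Let $\nu$ be an ergodic measure on $\Gamma$ with $\int\varphi\,d\nu<0$. It is hyperbolic of index $k$. Proposition \ref{p.closing} gives $z\in\operatorname{supp}\nu$ and periodic points $p\to z$, with stable discs $\Delta$ of a fixed radius, nearly tangent to $E'(z)$.

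Suppose that, during a succession of $k$-rounds and far from its end, a point of the interval passes close to $z$. The image of the $k$-strip around this point has radius bounded below. By Lemma \ref{l.dom}, over a long fixed time it is expanded much more than $E'(z)$, so it is uniformly transverse to $E'(z)$. The closeness of $g$ to $g_0$ needed for this does not depend on $\nu$. Hence there are a ball $W_\nu$ around $z$ and a point $p\in W_\nu$ such that the strip crosses $\Delta$ whenever the orbit enters $W_\nu$. By degree theory, the crossing persists under small continuous displacements of the strip and of $\Delta$.

The invariant measures on $\Gamma$ with $\int\varphi\le-\beta/10$ form a compact set, and each of them gives positive mass to some $W_\nu$. So a finite union $W$ of these balls has positive mass for all of them. Add the corresponding orbits to $P$ and the forward orbits of their discs to $S_{g_0}$.

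Let $X$ be the maximal invariant set of $\Gamma\setminus W$. All its invariant measures satisfy $\int\varphi>-\beta/10$. Therefore, for all large $T$,
\begin{equation}\label{e.X}
a_{k+1}(Dg_0^T(z))\ge e^{-\beta T/5}\qquad\text{for }z\in X.
\end{equation}
The set $X$ is disjoint from the new part of $S_{g_0}$, since otherwise it would contain one of the points $p\in W$.

\smallskip
\emph{Step 3: the perturbation.} Take cutoff functions $0\le\chi_a\le1$ supported in the charts, with $\sum_a\chi_a\ge1$ near $X$, all vanishing near the new part of $S_{g_0}$. Let $\xi$ be a smooth $1$-periodic function with $|\xi|\le1$ and $|\xi'|\le C/\eta$, such that $\xi'=1$ outside the $\eta$-neighborhood of $\mathbb Z$. In the chart $a$ put
$$h_a(y)=y+\beta\tau\chi_a(y)\big(\xi(y^1/\tau),\dots,\xi(y^d/\tau)\big),$$
and let $g_*=g_0\circ h_1\circ\dots\circ h_A$.

For small $\tau$, the map $g_*$ is $C\beta/\eta$-close to $g_0$ in the $C^1$ topology and $C\beta\tau$-close in the $C^0$ topology. So Step 1 applies to it and to its neighbors. The new discs remain in the stable manifolds of the new orbits. Outside the walls,
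$$Dg_*=e^{\phi}Dg_0+o(1)\qquad(\tau\to0),$$
where $0\le\phi\le A\beta$ everywhere and $\phi\ge\beta/2$ near $X$.

Let $g$ be very close to $g_*$, and let a $k$-strip of width $\rho$ be given. Bring it to width $\rho_k$ and play $k$-rounds as in Step 1. Fill any incomplete last round with arbitrary plain children. If no capture occurs, the orbits of the interval avoid the walls and $W$, apart from bounded initial and final periods. As $\tau\to0$ and $g$ approaches $g_*$, their segments in the remaining period accumulate on $g_0$-orbits. These orbits lie in $X$, because the scalar factor $e^\phi$ does not affect \eqref{e.gap} and changes the rate in \eqref{e.exp} by less than $c/2$.

Fix a large $T$, then a small $\tau$, and then a small neighborhood of $g_*$ as the new $\cV$. By \eqref{e.X}, we have $a_{k+1}(s,s+T)\ge e^{\beta T/4}$ outside bounded initial and final periods. Lemma \ref{l.dom} now gives $(H_{k+1})$. Only the initial period depends on $\rho$.

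\smallskip
\emph{The last step.} For $k=d$ the set $\Gamma$ is uniformly expanding, so it is a finite union of periodic sources. Add them to $P$ and to $S_{g_0}$, and shrink $\cV$ around $g_0$. A long enough succession of $d$-rounds passes so close to $\Gamma$ that the image of the strip contains a ball of definite radius around a source. So every $d$-strip is captured. \qed

%----------------------------------------------------------
\section{Proof of Theorem \ref{t.down}}\label{s.down}
%----------------------------------------------------------

Write $B(P_g,\theta)$ for the $\theta$-neighborhood of $P_g$, and consider the following property of $g\in\cV$.

\begin{quote}
$(A_k^\theta)$ For every $\rho>0$ there is $n_0$ such that $g^n(\Sigma)$ meets $B(P_g,\theta)$ for every $n\ge n_0$ and every $k$-strip $\Sigma$ of width at least $\rho$.
\end{quote}

We show by descending induction on $k$ that, for every $\theta$, it holds on an open and dense subset of $\cV$. The case $k=1$ proves the theorem, since the $n_0$-th preimage of any leaf contains a $1$-strip of a fixed width. The case $k=d$ follows from Theorem \ref{t.up}.

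Let $k<d$, and let $g_0\in\cV$ be smooth and satisfy $(A_{k+1}^{\theta/8})$. It is enough to find $g$ arbitrarily close to $g_0$, and an integer $n_*$, such that
\begin{equation}\label{e.goal}
g^n(\Sigma)\cap B(P_g,\theta/2)\ne\emptyset\qquad\text{for }n_*\le n\le n_*+mN_k
\end{equation}
for every $k$-strip of width $\rho_k$. Indeed, this persists near $g$ with $\theta$ in place of $\theta/2$. Lemma \ref{l.rounds} then extends it to all widths and all large times.

\subsection{The random perturbation}

Let $\eps$ be small and let $\tau\to0$. Take a maximal $\tau$-separated set $Y$ in a compact neighborhood, inside $R$, of the compact set of (B2). In the charts of the balls of $R$ put
$$h(x)=x+\eps\tau\sum_{y\in Y}\chi(|x-y|/\tau)\,w_y,\qquad g=g_0\circ h.$$
Here $\chi=1$ on $[0,2]$ and $\chi=0$ on $[3,\infty)$, and the $w_y$ are independent and uniform in the unit ball. The map $g$ is $C\eps$-close to $g_0$ in the $C^1$ topology and $C\eps\tau$-close in the $C^0$ topology.

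All branches and rounds below are taken for $g_0$. By (B2), $g=g_0$ along plain generations. Along a marked generation, $g^m=H\circ g_0^m$, where
$$H=g_0^{m-t_*}\circ h\circ g_0^{t_*-m}.$$
Captures will be used only within a bounded number of generations from a current strip. So they have a fixed margin $\kappa$, and we take $\eps$ so small that they apply to every such $g$.

\subsection{Reduction to polynomially many strips}

Let $A$ be a large constant, fixed below. Given a $k$-strip of width $\rho_k$, play $T=\lceil A'\log(1/\tau)\rceil$ $k$-rounds. If a capture occurs, then \eqref{e.goal} will hold for this strip, for every value of the $w_y$. Otherwise pass to the marked child. We get a strip $\Sigma^*$ over it, of definite width.

Sort the original strips into classes according to two data at the end of the first round: the flag, up to $\delta/4$, and a point of the pulled back interval, up to $B^{-mN_kT-m}$. The number of classes is polynomial in $1/\tau$. Choose a representative in each class, with its strip $\Sigma^*$.

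Apply Lemma \ref{l.discs}(ii) and (iii) along the branch of the representative, taking for $D'$ the strip of any other member at the end of its first round. Here $\zeta\le C/a_k$. If $A'$ is large compared with $A$, the $g$-image of that member at the end of the marked generation contains
\begin{equation}\label{e.net}
H(\psi(\Sigma^*)),\qquad\text{with $\psi$ continuous and $\tau^A$-close to the inclusion.}
\end{equation}

From now on we count time from the end of the marked generation. We shall follow orbits for a time at most $C_3\log(1/\tau)$, with $C_3$ independent of $A$. We choose $A>C_3\log B+1$. Then the error caused by $\psi$ tends to $0$, and it is enough to treat $H(\Sigma^*)$ with a fixed margin.

\subsection{Independent trials}

Bring $\Sigma^*$ to width $\rho_k$, and play $\lfloor c\log(1/\tau)\rfloor$ $k$-rounds with all possible choices of plain children. For small $c$ this gives at least $\tau^{-\alpha}$ branches, for some $\alpha>0$, whose intervals are $\tau^{1/2}$ apart. Continue each of them until the end of the first round at which $a_k\ge C_4/\tau$, where $C_4$ is a large constant fixed before $\eps$. This happens at a generation $n_1\le C\log(1/\tau)$, and then $a_k\asymp1/\tau$. We call these branches \emph{trials}.

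Suppose a capture occurs on the way. Apply Lemma \ref{l.discs}(iii) to $D'=H(\Sigma^*)$, with $\zeta=C\eps\tau$. The captured strip is displaced by at most $C\eps<\kappa/2$. So \eqref{e.goal} will hold for the whole class, for every value of the $w_y$. We may therefore assume that no capture occurs.

Put $n_2=\lceil C_5\log(1/\tau)\rceil$ with $C_5$ large, and let $j_0$ be a large constant. We take $n_*$ to be the moment which corresponds to $mn_2+j_0$ in our present count of time. Fix $j\in[j_0,j_0+mN_k]$.

\begin{lemma}\label{l.trial}
There is $c_*>0$, independent of $\tau$, with the following property. Each trial has an event of probability at least $c_*$ on which $g^{mn_2+j}(H(\psi(\Sigma^*)))$ meets $B(P_g,\theta/2)$, for all $\psi$ as in \eqref{e.net}. The event depends only on those $w_y$ with $g_0^{m-t_*}(y)$ within $C\tau$ of the interval of the trial.
\end{lemma}

\begin{proof}
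Let $x$ be a point of the interval. Choose $y\in Y$ within $\tau$ of $g_0^{t_*-m}(x)$. Let $(F_i)$ be the flag of $\Sigma^*$, let $e\in F_{k+1}\cap F_k^\perp$ be a unit vector, and let $e'$ be the unit vector in the direction of $Dg_0^{t_*-m}(x)e$. Write $w_y=w^\perp+se'$. Fix $w^\perp$ with $|w^\perp|\le1/2$, and fix the other nearby vectors. We show that a set of $s\in[-3/4,3/4]$ of definite measure works, whatever the distant vectors are. All the conditions will hold with a margin, so the successful values of the nearby vectors may be taken to form an open set. Fubini's theorem then gives the lemma.

Let $D\subset\Sigma^*$ be the disc of radius $c\tau$ around $x$, and put $D_s=H(D)$ for the value $s$. For small $c$ and $\eps$, the union $D^+$ of the $D_s$, $|s|\le3/4$, is a $(k+1)$-disc tangent to the cone of $F_{k+1}$. The parameter $s$ is a $C^1$ function on $D^+$, with gradient $\asymp1/\eps\tau$.

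Fix $|s|\le1/2$. Since $C_4$ is large, Lemma \ref{l.discs}(ii) shows that the preimage of the last strip of the trial lies well inside $D$. By Lemma \ref{l.discs}(iii), $g_0^{mn_1}(D_s)$ contains a graph over that strip, very close to it. This graph is a $k$-strip of width at least $\rho_k/2$, over the lift of the last arc, with the same flag. From it we play $(k+1)$-rounds, after the bounded initial period of Lemma \ref{l.rounds}, and stop at a generation $n_3\in[n_2-N_{k+1},n_2]$. If a capture occurs, then $s$ and all close enough values work.

Otherwise, consider the orbits of the final arc from time $0$. The flags agree at generation $n_1$, so Lemmas \ref{l.dom} and \ref{l.discs} apply to these orbits. Since $C_5$ is large, the later expansion outweighs the first $n_1$ generations. Thus \eqref{e.exp} holds for $k+1$, with $t=mn_3$, all initial times, and uniform constants. By Lemma \ref{l.discs}(i), $g_0^{mn_3}(D^+)$ contains a $(k+1)$-strip $\Sigma^+$ of definite width over the final arc, whose points follow plain generations.

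Put $a=a_{k+1}(0,mn_3)$. Compare the Jacobians along $D^+$ and along the discs $D_{s'}$, using Lemmas \ref{l.dom} and \ref{l.discs}(ii). We see that the parameter, carried to $\Sigma^+$, has gradient $\asymp1/(\eps\tau a)$. In particular its values on $\Sigma^+$ lie in an interval $J_s$ centered at $s$, of length $C/(\eps\tau a)$.

Apply $(A_{k+1}^{\theta/8})$ for $g_0$ to the inner half of $\Sigma^+$. If $j_0$ is large, we get a point that $g_0^{m(n_2-n_3)+j}$ sends into $B(P_{g_0},\theta/8)$. The exponent is bounded. So a ball of definite radius around this point in $\Sigma^+$ is sent into $B(P_g,\theta/4)$ by the same iterate of every $g$. The values of the parameter on this ball fill a definite proportion of $J_s$. Each such value $s'$ works, because $g=g_0$ along the corresponding orbit of $D_{s'}$ up to time $mn_3$.

Thus every $s\in[-1/2,1/2]$ is the center of an interval in which a definite proportion of the values work. Vitali's covering lemma finishes the proof.
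\end{proof}

Different trials depend on disjoint sets of the $w_y$. So a given class and a given $j$ fail with probability at most $(1-c_*)^{\tau^{-\alpha}}$. The number of classes is polynomial in $1/\tau$, and the number of values of $j$ is bounded. For small $\tau$, some choice of the $w_y$ therefore satisfies \eqref{e.goal} for all strips. Since $\eps$ is arbitrarily small, the induction is complete. \qed

%----------------------------------------------------------
\section{Proof of Theorems \ref{main} and \ref{robust}}\label{s.end}
%----------------------------------------------------------

\subsection{Proof of Theorem \ref{main}}

The sets $\cV$ of Theorem \ref{t.up} have dense union in $\cP$. In each of them we apply Theorem \ref{t.down} to a sequence $\theta\to0$. So for generic $f\in\cP$ there is a finite set $P$ of hyperbolic periodic orbits such that the closure of every leaf meets $P$.

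Distinct minimal sets are disjoint, and each meets $P$. So there are finitely many, and $f$ permutes them. By Theorem \ref{t.generic}(1), the orbit of each minimal set is a quasi-attractor. Minimal sets are connected, so they are the components of these orbits.

Conversely, a quasi-attractor is a union of leaves, so it contains a minimal set. Two quasi-attractors that meet are equal, so it is the orbit of that minimal set. If there is no trapping region, then $M$ is a connected quasi-attractor, and hence a minimal set. \qed

\subsection{Proof of Theorem \ref{robust}}

Take a small open subset of $\mathcal O$ on which a periodic point $p$ of index $u=\dim E^u$ has a continuation. We shrink this set several times.

Apply Theorems \ref{t.blender} and \ref{t.up} to the inverse maps, with the bundle $E^s$. Every open set then has a backward iterate containing a $d$-strip, and this strip is captured. So there is a finite set $P$ of hyperbolic periodic orbits such that $W^u(P_g)$ is dense for every $g$ in an open set. All their indices are at least $u$.

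Let $i>u$ be at most the largest of these indices. By Theorem \ref{t.generic}(2), we can create a cycle between saddles of indices $i$ and $i-1$. Theorem \ref{t.BD} gives a smaller open set on which the unstable manifold of some orbit of index $i-1$ accumulates on that of some orbit of index $i$. We do this for each $i$. Then we pass to a neighborhood of a generic map, where any two of these finitely many orbits, together with $P$ and $O(p)$, are homoclinically related if they have equal index. By the $\lambda$-lemma, $W^u(O(p_g))$ is now dense for every $g$ in an open set.

Choose $f$ in this set with $\cW^u$ minimal, using Theorem \ref{main}. The manifold $W^s(p)$ is transverse to $E^u$ and has complementary dimension. By compactness, every strong unstable ball of some fixed radius crosses $W^s_{loc}(p)$. This persists for $g$ near $f$.

Apply this to the preimages of a leaf of $g$. The $\lambda$-lemma shows that the closure of the leaf contains the unstable manifold of each point of $O(p_g)$. Hence every leaf is dense. \qed

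\end{document}
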